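\documentclass[11pt]{article}

\usepackage{amssymb, amsfonts, amsmath, amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{definition-and-remark}[theorem]{Definition and Remark}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{notation-and-remark}[theorem]{Notation and Remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand{\bE}{{\mathbb E}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bN}{{\mathbb N}}
\newcommand{\bR}{{\mathbb R}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\Cat}{\mathrm{Cat}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\tF}{\widetilde{F}}
\newcommand{\meone}{{\underline{m}}^{(1)}}
\newcommand{\mek}{{\underline{m}}^{(k)}}
\newcommand{\heading}[1]{\bigskip\refstepcounter{section}
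\begin{center}{\bf\large \thesection. #1}\end{center}}

\begin{document}

\begin{center}
{\bf\Large Gaussian asymptotics for meandric numbers,}

\vspace{6pt}

{\bf\Large and an effective estimate for meanders}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent
We prove Kargin's conjecture that the number of components of a uniformly
random meandric system is asymptotically normal, with linear variance.
The result holds in local form, so it gives an asymptotic formula for
the number of meandric systems with $k$ components throughout the central
range of $k$. Asymptotic normality holds, more generally, for every
additive statistic which is Lipschitz under removal of edges. We also
show that the number of meanders on $2n$ bridges is within a factor
$\exp(O(\sqrt n\log n))$ of the $n$-th power of its growth constant.
In particular, this constant is computable.
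\end{abstract}

\heading{Introduction}

Mark $2n$ points on a horizontal line and join them in pairs by
non-crossing arches, once in the upper half-plane and once in the lower
one. The result is a {\em meandric system on $2n$ bridges}. Its arches
fit together into closed curves, called {\em components}, and a system
with only one component is a {\em meander}. The {\em meandric number}
$\mek_n$ counts the systems on $2n$ bridges which have $k$ components.
Thus $\sum_k\mek_n=\Cat_n^2$, where $\Cat_n=\frac1{n+1}\binom{2n}{n}$.

The asymptotic behaviour of these numbers has been studied since the work
of Lando and Zvonkin \cite{LZ} and of Di Francesco, Golinelli and Guitter
\cite{DGG97}. Nica \cite{N} approached it through the lattice $NC(n)$ of
non-crossing partitions and through free probability, where the
$\meone_n$ appear as free cumulants and the polynomials
$\sum_k\mek_nt^k$ appear as moments. Asymptotic formulas are known when
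$n-k$ is fixed \cite{DGG97,FN}, but such systems form an exponentially
small fraction of the total.

To describe the bulk, let $M_n$ be a uniformly random meandric system on
$2n$ bridges, and let $\#(M_n)$ be its number of components. Goulden,
Nica and Puder \cite{GNP} and Kargin \cite{K} showed that the mean of
$\#(M_n)$ is of order $n$. F\'eray and Th\'evenin \cite{FT} then proved
that $\#(M_n)/n$ converges in probability to a constant
$\kappa\in[0.207,0.292]$. Kargin conjectured that $\#(M_n)$ is
asymptotically normal with linear variance (see \cite{K} and
\cite[Section 1.1]{FT}). The closest earlier result is due to Janson and
Th\'evenin \cite{JT}, who proved a central limit theorem for the number of
components of one fixed shape. The analogous question for seaweed
meanders, which typically break into small pieces, is studied in
\cite{Lu}. Our main result settles the conjecture, in a local form.

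\begin{theorem}\label{thm:11}
There exists $\sigma\in(0,\infty)$ such that $(\#(M_n)-\kappa n)/\sqrt n$
converges, in distribution and in moments, to the normal law
$N(0,\sigma^2)$. Moreover, as $n\to\infty$ one has, uniformly in $k$,
\begin{equation}\label{eqn:llt}
\mek_n=\frac{16^n}{\sigma\sqrt{2\pi^3}\;n^{7/2}}
\left(\exp\Bigl(-\frac{(k-\kappa n)^2}{2\sigma^2n}\Bigr)+o(1)\right).
\end{equation}
\end{theorem}

The distance between two partitions in the Hasse diagram of $NC(n)$ is
$n$ minus the number of components of the associated meandric system
(see \cite{GNP}). So Theorem \ref{thm:11} is also a local limit theorem
for the distance between two independent uniform non-crossing partitions.

The central limit theorem uses very little about components. Regard a
meandric system as a graph, whose edges are the arches and the segments
of the line between consecutive points. Call a graph statistic
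{\em admissible} if it is additive over disjoint unions and changes by a
bounded amount when an edge is removed (see Definition \ref{def:adm}).
No locality is required.

\begin{theorem}\label{thm:12}
For every admissible statistic $\Phi$ there exist $\kappa_\Phi\in\bR$ and
$\sigma_\Phi\ge0$ such that $(\Phi(M_n)-\kappa_\Phi n)/\sqrt n$
converges, in distribution and in moments, to $N(0,\sigma_\Phi^2)$.
\end{theorem}

The difficulty is that the left and right halves of $M_n$ are joined by
about $\sqrt n$ arches. The effect of cutting these arches is as large as
the fluctuations to be measured. We show that this effect is a
deterministic linear function of the numbers of upper and lower arches
that were cut, up to an error which is smaller than $\sqrt n$ by a power
of $n$. A boundary term added to $\Phi$ then cancels the linear part. The
estimate behind this is a bound on minimal cuts, proved by induction on
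scales. It is related to the fact that distances in such random maps are
much smaller than $\sqrt n$, which is known through Liouville quantum
gravity \cite{DG,BGP}. Our proof uses only simple random walks.

Formula (\ref{eqn:llt}) says little about $k=1$. In that case one has
$\meone_{n+n'}\ge\meone_n\,\meone_{n'}$ (see \cite{LZ,AP}), and hence
\begin{equation}\label{eqn:fekete}
c^{(1)}:=\lim_{n\to\infty}\bigl(\meone_n\bigr)^{1/n}
=\sup_n\bigl(\meone_n\bigr)^{1/n}.
\end{equation}
Albert and Paterson \cite{AP} proved that $11.380\le c^{(1)}\le12.901$,
and the upper bound was lowered to $12.806$ in \cite{CDDV}. It is
predicted in \cite{DGG00} that $\meone_n/(c^{(1)})^n$ is of order
$n^{-(29+\sqrt{145})/12}$. We do not prove this prediction. We do obtain
what appears to be the first rate of convergence in (\ref{eqn:fekete}),
an analogue of the Hammersley--Welsh bound for self-avoiding walks
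\cite{HW}.

\begin{theorem}\label{thm:13}
There is an effectively computable constant $C$ such that
\[
\bigl(c^{(1)}\bigr)^n\,e^{-C\sqrt n\,\log(2n)}\ \le\ \meone_n\ \le\
\bigl(c^{(1)}\bigr)^n,\qquad\forall\,n\in\bN.
\]
In particular, $c^{(1)}$ is a computable real number.
\end{theorem}

Section 2 sets up the encoding by words and records two general
probabilistic lemmas. Section 3 contains the estimates on cuts and
constructs the boundary term. Theorems \ref{thm:12} and \ref{thm:11} are
deduced in Section 4. Section 5, which can be read on its own, proves
Theorem \ref{thm:13}.

\heading{Background on words and on almost additive functions}

We write $\|\cdot\|_p$ for the $L^p$-norm of a random variable. The
letters $C$ and $C_p$ denote constants which may change from line to
line. The encoding below is standard; see for instance \cite{CKST,FT}.

\begin{notation-and-remark}\label{def:words}
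$1^o$ A {\em word} of length $|w|=N$ is a sequence $w=w_1\cdots w_N$ of
letters $w_j=(x_j,y_j)\in\{-1,1\}^2$. Its {\em upper} and {\em lower
walks} are $X_j=x_1+\cdots+x_j$ and $Y_j=y_1+\cdots+y_j$, for
$0\le j\le N$. Their final values are denoted by $X(w)$ and $Y(w)$.
Subwords always consist of consecutive letters. A {\em uniform} word or
infinite sequence is one whose letters are independent and uniformly
distributed.

$2^o$ The graph $\Gamma(w)$ has vertices $1,\ldots,N$ and three types of
edges, all directed from left to right. There is a {\em river edge} from
$j$ to $j+1$. There is an {\em upper arch} from $i$ to $j$ when $x_i=1$
and $j$ is the first index after $i$ with $X_j=X_{i-1}$. {\em Lower
arches} are defined in the same way from $Y$. The graph of a subword of
$w$ is an induced subgraph of $\Gamma(w)$.

$3^o$ A vertex which lies on no upper arch is {\em upper-loose}. The
number of such vertices is $b^+(w)=X(w)-2\min_jX_j$. Define
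{\em lower-loose} vertices and $b^-(w)$ similarly, and put $b=b^++b^-$.
By Doob's inequality, a uniform word of length $N$ has
\begin{equation}\label{eqn:b}
\|b(w)\|_p\le C_p\sqrt N,\qquad 2\le p<\infty.
\end{equation}
A word is {\em closed} if $b(w)=0$. We identify the closed words of
length $2n$ with the meandric systems on $2n$ bridges.

$4^o$ The {\em reversal} of $w$ is $w^*=(-w_N)\cdots(-w_1)$. The
{\em flip} of $w$ is obtained by exchanging the two coordinates of each
letter. These operations reflect the picture of $\Gamma(w)$ in a vertical
and in a horizontal line, respectively. Both preserve uniformity.
\end{notation-and-remark}

\begin{definition-and-remark}\label{def:adm}
Consider all subgraphs of the graphs $\Gamma(w)$, up to isomorphisms which
preserve the types and directions of edges. This class is closed under
disjoint unions. A real function $\Phi$ on it is an {\em admissible
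statistic} if
\[
\Phi(\Gamma\sqcup\Gamma')=\Phi(\Gamma)+\Phi(\Gamma')
\quad\mbox{and}\quad
\sup_{\Gamma,\,e}\,|\Phi(\Gamma)-\Phi(\Gamma-e)|<\infty,
\]
where $e$ runs through the edges of $\Gamma$. We write $\Phi(w)$ for
$\Phi(\Gamma(w))$.

The number of cycles made only of arches is admissible, since an arch
lies on at most one such cycle. On closed words it is the number of
components. Other examples are the number of such cycles whose length
belongs to a prescribed set, the independence number, and the number of
copies of a fixed connected graph. The last example includes the shape
counts of \cite{JT}.
\end{definition-and-remark}

\begin{notation}\label{def:ladder}
$1^o$ A {\em ladder word of height $m\ge0$} is a word whose upper walk
ends at $-m$ and does not visit $-m$ earlier. It has exactly $m$
upper-loose vertices. The only ladder word of height $0$ is empty.

$2^o$ Given a uniform infinite sequence, let $T_j$ be the first time when
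its upper walk visits $-j$. For an integer interval $I=(i,j]$, let
$\Lambda_I$ be the subword in positions $(T_i,T_j]$, and put
$\Lambda_j=\Lambda_{(0,j]}$. Then $\Lambda_I$ is a ladder word of height
$|I|$. By the strong Markov property, the words $\Lambda_{(j-1,j]}$,
$j\ge1$, are independent and identically distributed (i.i.d.).

$3^o$ A {\em dyadic interval} has the form $(i2^h,(i+1)2^h]$, with
integers $i,h\ge0$. Let $\cD(j)$ be the set of maximal dyadic intervals
contained in $(0,j]$. They partition $(0,j]$, and their lengths decrease
strictly from left to right.
\end{notation}

The next two lemmas are of a familiar kind. The first is a chaining
bound. The second uses the dyadic decomposition known, for instance, from
the study of the range of a random walk \cite{LG}.

\begin{lemma}\label{lemma:chain}
Let $a\ge3/4$. Suppose that non-negative random variables $V_I$ satisfy
$\|V_I\|_2\le K|I|^a$ for all dyadic $I\subseteq(0,2^m]$. Then
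\[
\Bigl\|\max_{j\le2^m}\sum_{I\in\cD(j)}V_I\Bigr\|_2\le7K\,2^{ma}.
\]
\end{lemma}

\begin{proof}
The sum has at most one term of each length $2^h$. The maximum of the
$2^{m-h}$ variables of that length has norm at most
$2^{(m-h)/2}K2^{ha}\le K2^{ma}2^{-(m-h)/4}$. Sum over $h$, and use
$(1-2^{-1/4})^{-1}<7$.
\end{proof}

\begin{lemma}\label{lemma:add}
Let $\xi_1,\xi_2,\ldots$ be i.i.d.\ with values in a countable set, let
$f$ be a real function on finite sequences, and put
$f_{(i,j]}=f(\xi_{i+1},\ldots,\xi_j)$. Let $p\ge2$ and
$\gamma\in(0,1)\setminus\{\frac12\}$. Suppose that $f_{(0,1]}$ is bounded
and that
\[
\|f_{(0,N]}-f_{(0,j]}-f_{(j,N]}\|_p\le CN^\gamma,\qquad 0<j<N.
\]

$1^o$ The limit $\theta=\lim_N\bE f_{(0,N]}/N$ exists, and
$\|f_{(0,N]}-\theta N\|_p\le CN^{\max(\gamma,1/2)}$.

$2^o$ Let $S_N^{(h)}$ be the sum of $f_I-\bE f_I$ over the dyadic
intervals $I\subseteq(0,N]$ of length $2^h$. If $\gamma<1/2$, then
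\[
\limsup_{N\to\infty}N^{-1/2}\,\|f_{(0,N]}-\theta N-S_N^{(h)}\|_p
\le C\,2^{-h(1/2-\gamma)}.
\]
\end{lemma}

\begin{proof}
The numbers $e_h=\bE f_{(0,2^h]}$ satisfy
$|e_{h+1}-2e_h|\le C2^{h\gamma}$. Hence $2^{-h}e_h$ has a limit $\theta$,
and $|e_h-\theta2^h|\le C2^{h\gamma}$. Put $\bar f_I=f_I-\bE f_I$. Split
off the members of $\cD(N)$ from left to right. When $I$ is split off,
the interval being split has length less than $2|I|$. Therefore
\begin{equation}\label{eqn:add1}
\Bigl\|f_{(0,N]}-\theta N-\sum_{I\in\cD(N)}\bar f_I\Bigr\|_p\le CN^\gamma.
\end{equation}
For a dyadic interval $I$ with halves $I',I''$, put
$d_I=\bar f_I-\bar f_{I'}-\bar f_{I''}$. By telescoping,
\begin{equation}\label{eqn:add2}
\sum_{I\in\cD(N),\ |I|\ge2^h}\bar f_I
=S_N^{(h)}+\sum_{h<l\le\log_2N}\ \
\sum_{\substack{I\subseteq(0,N]\ \mathrm{dyadic}\\|I|=2^l}}d_I.
\end{equation}
By the Marcinkiewicz--Zygmund inequality, a sum of $m$ independent
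centred variables, each of $L^p$-norm at most $t$, has $L^p$-norm at most
$C_pt\sqrt m$. So the inner sum in (\ref{eqn:add2}) has norm at most
$C\sqrt N\,2^{l(\gamma-1/2)}$, and $\|S_N^{(0)}\|_p\le C\sqrt N$. Taking
$h=0$ gives $1^o$. For fixed $h$, the members of $\cD(N)$ shorter than
$2^h$ contribute a term of bounded norm to (\ref{eqn:add1}). This
gives $2^o$.
\end{proof}

\heading{Short cuts and seams}

We first measure how hard it is to separate the upper-loose vertices of a
word from its lower-loose vertices.

\begin{definition-and-remark}\label{def:tau}
Let $w$ be a non-empty word. The {\em cost} of a set $U$ of vertices of
$\Gamma(w)$ is the sum of three numbers: the number of edges between $U$
and its complement, the number of upper-loose vertices outside $U$, and
the number of lower-loose vertices inside $U$. Put
\[
\tau(w)=2+\min_U\,\mathrm{cost}(U),
\]
and put $\tau=0$ on the empty word. The function $\tau$ is invariant
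under reversal. It is also invariant under flip, as one sees by replacing
$U$ with its complement. Moreover,
\begin{equation}\label{eqn:tau}
\tau(w)\le2+\min\bigl(b^+(w),b^-(w)\bigr),\qquad
\tau(uv)\le\tau(u)+\tau(v).
\end{equation}
For the first inequality, take $U$ to be empty or to contain all
vertices. For the second, let $U$ be the union of optimal sets for $u$
and $v$. A new upper arch between $U$ and its complement has an endpoint
outside $U$. That endpoint was already paid for, and it is no longer
upper-loose. New lower arches are treated in the same way, and the one
new river edge is absorbed by the constant $2$.
\end{definition-and-remark}

By (\ref{eqn:tau}) we have $\tau(\Lambda_r)\le3r$. The next proposition
improves this by a power of $r$. The reason is that, at every scale,
there is a fixed positive probability that a cut along the lower side of
part of the word is shorter than the cut along its upper side.

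\begin{proposition}\label{prop:cut}
There exist $a\in[3/4,1)$ and $C$ such that
$\|\tau(\Lambda_r)\|_2\le Cr^a$ for all $r\in\bN$.
\end{proposition}

\begin{proof}
By subadditivity over $\cD(r)$, it suffices to treat powers of $2$. We
work with a uniform two-sided sequence $(\omega_j)_{j\in\bZ}$, where
$X$, $Y$ and $\Lambda$ refer to $\omega_1\omega_2\cdots$. Let $E_r$ be
the event that
\[
\min_{0\le j\le r^2}X_j>-r,\qquad X_{r^2}<-r/2,\qquad
\max_{0\le j\le r^2}|Y_j|<r/12.
\]
By Donsker's theorem there are $c>0$ and $r_0$ such that $\bP(E_r)\ge c$
for $r\ge r_0$. Fix a power of two $A\ge\max(r_0,2)$ so large that
\[
\lambda:=A\sqrt{1-7c/16}+38\sqrt A<A,
\]
and choose $a\in[3/4,1)$ with $\lambda\le A^a$. Put $K=3A$. We prove by
induction that $\|\tau(\Lambda_r)\|_2\le Kr^a$ for all powers of two $r$.
This is clear for $r\le A$. Let $r>A$, assume the bound for all smaller
powers of two, and put $s=r/A$ and $t=Ks^a$.

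\vspace{6pt}

{\em Claim.} The non-negative variable
$D=\max_{0\le j\le r}\bigl(\tau(\Lambda_j)-jt/s\bigr)$ satisfies
$\|D\|_2\le9\sqrt A\,t$.

{\em Verification of Claim.} For $0\le i<A$ put
\[
\tau_i=\tau\bigl(\Lambda_{(is,(i+1)s]}\bigr),\qquad
R_i=\max_{0\le j\le s}\tau\bigl(\Lambda_{(is,is+j]}\bigr).
\]
The $\tau_i$ are i.i.d., with $\bE\tau_i\le\|\tau_i\|_2\le t$. The
induction hypothesis, subadditivity and Lemma \ref{lemma:chain} give
$\|R_i\|_2\le7t$. If $is\le j\le(i+1)s$, then
$\tau(\Lambda_j)\le\sum_{l<i}\tau_l+R_i$ and $it\le jt/s$. Hence
\[
D\le\max_{i<A}\Bigl|\sum_{l<i}(\tau_l-\bE\tau_l)\Bigr|+\max_{i<A}R_i.
\]
The first term has norm at most $2\sqrt A\,t$, by Doob's inequality. The
second has norm at most $7\sqrt A\,t$. This proves the claim.

\vspace{6pt}

We always have $\tau(\Lambda_r)\le At+D$. Suppose now that $E_r$ occurs,
so that $\Lambda_r$ has more than $r^2$ letters. Cut it at the first and
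at the last time when $Y$ attains its minimum over $[0,r^2]$, and also at
time $r^2$. This gives $\Lambda_r=v_1v_0v_2v_3$, with the following
properties.
\begin{itemize}
\item The flip of $v_1$ is a ladder word of height at most $r/12$. It is
an initial segment of the flip of $\omega_1\omega_2\cdots$.
\item We have $b^-(v_0)=0$, and so $\tau(v_0)\le2$.
\item The flip of $v_2^*$ is a ladder word of height at most $r/6$. It is
an initial segment of the flip of
$(-\omega_{r^2})(-\omega_{r^2-1})\cdots$.
\item The word $v_3$ is a ladder word of height $r+X_{r^2}\le r/2$. It is
an initial segment of $\omega_{r^2+1}\omega_{r^2+2}\cdots$.
\end{itemize}
The three infinite sequences in this list start at deterministic
positions, so each of them is uniform. Let $D_1,D_2,D_3$ be the variables
defined from them in the same way as $D$. Each has the law of $D$. The
three heights add up to at most $3r/4$, so on $E_r$ we have
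$\tau(\Lambda_r)\le\frac34At+2+D_1+D_2+D_3$. Thus, whether or not $E_r$
occurs,
\[
\tau(\Lambda_r)\le At\bigl(1-\tfrac14\mathbf 1_{E_r}\bigr)
+2+D+D_1+D_2+D_3.
\]
The triangle inequality now gives
\[
\|\tau(\Lambda_r)\|_2\le At\sqrt{1-7c/16}+2+36\sqrt A\,t
\le\lambda t\le Kr^a,
\]
which completes the induction.
\end{proof}

From here to the end of the proof of Theorem \ref{thm:12}, we fix an
admissible statistic $\Phi$. After rescaling, we assume that removing an
edge changes $\Phi$ by at most $1$.

\begin{definition}\label{def:seam}
Let $P,Q$ be ladder words of the same height $m$, and put
$\Gamma_0=\Gamma(P^*)\sqcup\Gamma(Q)$. In $\Gamma(P^*Q)$, the upper-loose
vertices of $P^*$ are joined to those of $Q$ by $m$ nested upper arches.
We call this set $S$ of arches the {\em seam} of $P$ and $Q$, and we put
\[
g(P,Q)=\Phi(\Gamma_0+S)-\Phi(\Gamma_0).
\]
Note that $|g(P,Q)|\le m$.
\end{definition}

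The effect of adding a seam depends only weakly on its surroundings.

\begin{lemma}\label{lemma:seam}
In the setting of Definition \ref{def:seam}, let $w$ be a word which
contains $P^*$ and $Q$ as disjoint subwords, not necessarily adjacent, in
such a way that the arches of $S$ belong to $\Gamma(w)$. Let $\Gamma$ be
a subgraph of $\Gamma(w)$ which contains $\Gamma_0$ and contains no arch
of $S$. Then
\[
|\Phi(\Gamma+S)-\Phi(\Gamma)-g(P,Q)|\le4\tau(P)+4\tau(Q).
\]
\end{lemma}

\begin{proof}
We may assume that $m\ge1$. Let $U$ be the union of sets of minimal cost
for $P^*$ and for $Q$. Let $H$ and $H'$ be the graphs induced on $U$ by
$\Gamma_0$ and by $\Gamma_0+S$, respectively. Call an edge of $\Gamma+S$
{\em bad} if it is not in $H'$, and it either belongs to $S$ or has an
endpoint in $U$.

A bad edge in $\Gamma_0$ joins $U$ to its complement. A bad edge in $S$
has an endpoint outside $U$ which is upper-loose in $P^*$ or in $Q$. Any
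other bad edge has an endpoint in $U$. It is not an upper arch, because
every vertex of $\Gamma_0$ already has its upper arch in $\Gamma_0+S$. So
it is either a lower arch at a vertex of $U$ which is lower-loose in
$P^*$ or $Q$, or one of the at most four river edges leaving the two
subwords. Comparing with Definition \ref{def:tau}, we see that there are
at most $\tau(P)+\tau(Q)$ bad edges.

Removing the bad edges turns $\Gamma+S$ into $H'\sqcup H''$ and turns
$\Gamma$ into $H\sqcup H''$, where $H''$ is the graph induced by $\Gamma$
on the complement of $U$. By admissibility,
\[
\bigl|\Phi(\Gamma+S)-\Phi(\Gamma)-\bigl(\Phi(H')-\Phi(H)\bigr)\bigr|
\le2\tau(P)+2\tau(Q).
\]
The graphs $H$ and $H'$ do not depend on $\Gamma$. Apply the same
inequality to $\Gamma=\Gamma_0$, and subtract.
\end{proof}

\begin{lemma}\label{lemma:theta}
Let $\Lambda$ and $\Lambda'$ come from two independent uniform sequences.
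There exists $\theta^+\in[-1,1]$ such that the variables
\[
L_m^+=\max_{0\le j\le m}\Bigl(|g(\Lambda_j,\Lambda_j')-\theta^+j|
+4\tau(\Lambda_j)+4\tau(\Lambda_j')\Bigr)
\]
satisfy $\|L_m^+\|_2\le Cm^a$ for all $m\in\bN$.
\end{lemma}

\begin{proof}
Put $g_I=g(\Lambda_I,\Lambda_I')$ and
$\tau_I=\tau(\Lambda_I)+\tau(\Lambda_I')$. Suppose that $(0,j]$ is
partitioned into intervals $I_1,\ldots,I_k$. The seam of $\Lambda_j$ and
$\Lambda_j'$ is then the disjoint union of the seams of the pairs
$\Lambda_{I_l},\Lambda_{I_l}'$. Add these seams one at a time, applying
Lemma \ref{lemma:seam} to the word $w=\Lambda_j^*\Lambda_j'$. We get
\begin{equation}\label{eqn:gadd}
\Bigl|g_{(0,j]}-\sum_lg_{I_l}\Bigr|\le4\sum_l\tau_{I_l}.
\end{equation}
By (\ref{eqn:gadd}) and Proposition \ref{prop:cut}, Lemma \ref{lemma:add}
applies with $\xi_j=(\Lambda_{(j-1,j]},\Lambda'_{(j-1,j]})$, $p=2$ and
$\gamma=a$. It gives $\theta^+$ such that
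$\|g_I-\theta^+|I|\,\|_2\le C|I|^a$. Since $|g_I|\le|I|$, we have
$|\theta^+|\le1$.

Now put $V_I=|g_I-\theta^+|I|\,|+8\tau_I$. By (\ref{eqn:gadd}) and
(\ref{eqn:tau}), the $j$-th term in the definition of $L_m^+$ is at most
$\sum_{I\in\cD(j)}V_I$. Round $m$ up to a power of two and apply
Lemma \ref{lemma:chain}.
\end{proof}

Exchanging the roles of upper and lower arches gives a constant
$\theta^-\in[-1,1]$ and variables $L_m^-$ with the same bound. We now add
the boundary term to $\Phi$.

\begin{proposition}\label{prop:defect}
Define
\[
F(w)=\Phi(w)+\tfrac12\theta^+b^+(w)+\tfrac12\theta^-b^-(w),\qquad
\delta(u,v)=F(uv)-F(u)-F(v).
\]

$1^o$ For all words $u,v$ one has $|\delta(u,v)|\le1+2\min(b(u),b(v))$.

$2^o$ For every $p\ge2$ there exists $\gamma_p\in(0,1/2)$ such that
$\|\delta(u,v)\|_p\le C_pN^{\gamma_p}$ whenever $u,v$ are independent
uniform words with $|u|+|v|=N$.
\end{proposition}

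\begin{proof}
We may assume that $u$ and $v$ are non-empty. The graph $\Gamma(uv)$ is
obtained from $\Gamma(u)\sqcup\Gamma(v)$ by adding a number $J^+$ of
upper arches, a number $J^-$ of lower arches, and one river edge. We have
$J^++J^-\le\min(b(u),b(v))$ and
$b^\pm(uv)=b^\pm(u)+b^\pm(v)-2J^\pm$. Hence
\begin{equation}\label{eqn:delta}
\delta(u,v)=\Phi(uv)-\Phi(u)-\Phi(v)-\theta^+J^+-\theta^-J^-,
\end{equation}
and $1^o$ follows.

For $2^o$, extend $u^*$ and $v$ to independent uniform infinite
sequences, with ladder words $\Lambda_j$ and $\Lambda_j'$. Then $u$ ends
with $\Lambda_{J^+}^*$, the word $v$ begins with $\Lambda'_{J^+}$, and
the new upper arches form the seam of these two ladder words. The new
lower arches have the same description after flipping. Add first the
upper seam, then the lower seam, and then the river edge. By
(\ref{eqn:delta}) and two applications of Lemma \ref{lemma:seam},
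\[
|\delta(u,v)|\le1+L_m^++L_m^-\qquad\mbox{on the event }\{b(v)\le m\}.
\]
Choose $\eta>0$ such that $\gamma_2:=a(\frac12+\eta)<\frac12$, and take
$m=\lceil N^{1/2+\eta}\rceil$. By (\ref{eqn:b}) and Markov's inequality,
$\bP(b(v)>m)\le CN^{-2}$. Since $|\delta(u,v)|\le CN$ always, Lemma
\ref{lemma:theta} gives $\|\delta(u,v)\|_2\le CN^{\gamma_2}$.

Finally, $1^o$ and (\ref{eqn:b}) give
$\|\delta(u,v)\|_{2p}\le C_p\sqrt N$. The case $p>2$ follows by
interpolating between $L^2$ and $L^{2p}$ with H\"older's inequality.
\end{proof}

\heading{Counting meandric systems by their number of components}

We first treat uniform words, and then condition them to be closed. For a
word $w$ of length $N$, let $W_N\in C([0,1],\bR^2)$ be the linear
interpolation of $j/N\mapsto(X_j,Y_j)/\sqrt N$.

\begin{proposition}\label{prop:free}
There exist $\mu,\alpha,\beta\in\bR$ and $s\ge0$ with the following
properties. Put
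\[
\tF(w)=F(w)-\mu|w|-\alpha X(w)-\beta Y(w),
\]
and let $w$ be a uniform word of length $N$. Then
$\|\tF(w)\|_p\le C_p\sqrt N$ for all $p\ge2$, and the pair
$(\tF(w)/\sqrt N,\,W_N)$ converges in distribution to $(sZ,B)$. Here
$B=(B^1,B^2)$ is a standard planar Brownian motion, and $Z$ is a standard
normal variable independent of $B$.
\end{proposition}

\begin{proof}
By Proposition \ref{prop:defect}, Lemma \ref{lemma:add} applies to $f=F$,
for every $p\ge2$, with the letters as the $\xi_j$. It gives $\mu$ such
that $\|F(w)-\mu N\|_p\le C_p\sqrt N$. This proves the moment bound for
any choice of $\alpha$ and $\beta$.

Fix $h$. As $v$ runs through consecutive blocks of length $2^h$, the
vectors $(F(v)-\bE F(v),X(v),Y(v))$ are bounded, centred and i.i.d. By
Donsker's theorem in $\bR^3$, the pair $(S_N^{(h)}/\sqrt N,W_N)$
converges in distribution to
\[
\bigl(s_hZ+\alpha_hB^1(1)+\beta_hB^2(1),\ B\bigr),
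\]
where $s_h\ge0$ and $s_h^2+\alpha_h^2+\beta_h^2=2^{-h}\Var F(v)\le C$.
Choose a sequence of values $h\to\infty$ along which
$(s_h,\alpha_h,\beta_h)$ has a limit $(s,\alpha,\beta)$. By Lemma
\ref{lemma:add}.2 and the usual approximation theorem
\cite[Theorem 3.2]{Bi}, the pair $((F(w)-\mu N)/\sqrt N,W_N)$ converges
in distribution, as $N\to\infty$, to
$(sZ+\alpha B^1(1)+\beta B^2(1),B)$. It remains to subtract the linear
function of $W_N(1)$.
\end{proof}

\begin{notation-and-remark}\label{rem:density}
Let $p_i(h)$ be the probability that a simple random walk started at $0$
stays non-negative for $i\ge1$ steps and ends at $h$. By the reflection
principle,
\[
p_i(h)=2^{-i}\,\frac{h+1}{i+1}\binom{i+1}{(i-h)/2}
\qquad\mbox{if }0\le h\le i\mbox{ and }h\equiv i\ (\mathrm{mod}\ 2),
\]
and $p_i(h)=0$ otherwise. We will use the standard facts that
\begin{equation}\label{eqn:ballot}
p_i(h)\le C(h+1)i^{-3/2}\ \ (h\ge0),\quad
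\sum_hp_i(h)\le Ci^{-1/2},\quad \sum_h(h+1)p_i(h)=1.
\end{equation}
Put $\varphi(t)=\sqrt{8/\pi}\,\max(t,0)\,e^{-t^2/2}$. Stirling's formula
also gives, for some $c>0$ and uniformly in $h\equiv i\ (\mathrm{mod}\ 2)$,
\begin{equation}\label{eqn:local}
i\,p_i(h)=\varphi(h/\sqrt i)+o(1),\qquad i\,p_i(h)\le Ce^{-ch^2/i}.
\end{equation}

The upper and lower walks of $M_n$ are independent uniform Dyck paths.
Let $i,j\ge1$ with $i+j\le2n$, and consider the subword of $M_n$ in
positions $(i,2n-j]$. By counting the ways to complete a word $v$, we see
that the law of this subword has density
\begin{equation}\label{eqn:density}
\rho_{i,j}(X(v),\min X)\,\rho_{i,j}(Y(v),\min Y)
\end{equation}
with respect to the uniform law. Here the minima are those of the walks
of $v$, and
\[
\rho_{i,j}(x,y)=\frac{4^n}{\Cat_n}\sum_{h\ge-y}p_i(h)\,p_j(h+x).
\]
Recall that $4^n/\Cat_n\sim\sqrt\pi\,n^{3/2}$.
\end{notation-and-remark}

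\begin{lemma}\label{lemma:ends}
For $1\le i\le n$, let $M_n^{[i]}$ be the word obtained by removing $i$
letters from each end of $M_n$. For every $p\ge2$ one has
$\|\tF(M_n)-\tF(M_n^{[i]})\|_p\le C_p\sqrt i$.
\end{lemma}

\begin{proof}
Put $T(v)=|\tF(v)|+2b(v)+1$. By Proposition \ref{prop:defect}.1, removing
a prefix or a suffix $v$ from a word changes $\tF$ by at most $T(v)$. We
remove the first $i$ letters of $M_n$ in stages: first one letter, which
has a bounded effect, and then the subwords $v_h$ in positions
$(2^h,\min(2^{h+1},i)]$, for all $h\ge0$ with $2^h<i$.

The subword $v_h$ is preceded by $2^h$ letters and followed by some number
$j\ge n$ of letters. So (\ref{eqn:ballot}) gives
\[
\rho_{2^h,j}(x,y)\le C\sum_lp_{2^h}(l)\,(l+1+|x|)
\le C\bigl(1+2^{-h/2}|x|\bigr).
\]
Since $|v_h|\le2^h$, the density (\ref{eqn:density}) of $v_h$ has bounded
$L^2$-norm under the uniform law. Under that law, $T$ has $L^{2p}$-norm
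at most $C_p2^{h/2}$, by (\ref{eqn:b}) and Proposition \ref{prop:free}.
The Cauchy--Schwarz inequality yields $\|T(v_h)\|_p\le C_p2^{h/2}$, and
the sum of these bounds is at most $C_p\sqrt i$. The last $i$ letters are
removed in the same way, with the roles of the two factors in
$\rho$ exchanged.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:12}]
Since $M_n$ is closed, we have $\tF(M_n)=\Phi(M_n)-2\mu n$. Put
$\kappa_\Phi=2\mu$ and $\sigma_\Phi^2=2s^2$. Lemma \ref{lemma:ends} with
$i=n$ shows that $\tF(M_n)/\sqrt n$ is bounded in every $L^p$. It is
therefore enough to prove convergence in distribution.

Fix $\varepsilon\in(0,1)$ and put $i=\lfloor\varepsilon n\rfloor$. By
(\ref{eqn:local}), the sum which defines $\rho_{i,i}$ is asymptotically a
Riemann sum with mesh $2/\sqrt i$. Uniformly in even $x$ and in $y\le0$
we get $\rho_{i,i}(x,y)=\Psi(x/\sqrt i,y/\sqrt i)+o(1)$, where
\[
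\Psi(x,y)=\frac{\sqrt\pi}{2\varepsilon^{3/2}}
\int_{-y}^\infty\varphi(t)\varphi(t+x)\,dt
\]
is bounded and continuous.

Let $v$ be a uniform word of length $2n-2i$, and let $\Theta_n$ be the
density of $M_n^{[i]}$ evaluated at $v$. The numbers $X(v)$ and $Y(v)$
are even, so the preceding estimate applies, and the $\Theta_n$ are
uniformly bounded. By Proposition \ref{prop:free}, the pair
$(\tF(v)/\sqrt n,\Theta_n)$ converges in distribution to
$(\sqrt{1-\varepsilon}\,\sigma_\Phi Z,\Theta)$. Here $\Theta$ is a
function of $B$, so it is independent of $Z$, and
$\bE\Theta=\lim\bE\Theta_n=1$. For every bounded continuous $\psi$ it
follows that
\[
\bE\,\psi\bigl(\tF(M_n^{[i]})/\sqrt n\bigr)
=\bE\bigl[\psi\bigl(\tF(v)/\sqrt n\bigr)\Theta_n\bigr]
\longrightarrow\bE\,\psi\bigl(\sqrt{1-\varepsilon}\,\sigma_\Phi Z\bigr).
\]
By Lemma \ref{lemma:ends}, the $L^2$-distance between $\tF(M_n)/\sqrt n$
and $\tF(M_n^{[i]})/\sqrt n$ is at most $C\sqrt\varepsilon$, with $C$
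independent of $n$ and $\varepsilon$. Letting $\varepsilon\to0$ completes
the proof.
\end{proof}

To pass to Theorem \ref{thm:11} we extract a binomial part from
$\#(M_n)$. This way of obtaining local limit theorems goes back to
McDonald \cite{McD}.

\begin{proof}[Proof of Theorem \ref{thm:11}]
Apply Theorem \ref{thm:12} to the number of components. The resulting
constant $\kappa_\Phi$ is the limit in probability of $\#(M_n)/n$, so it
equals $\kappa$. Put $\sigma=\sigma_\Phi$. We must show that $\sigma>0$
and that (\ref{eqn:llt}) holds.

Consider the $\lfloor n/2\rfloor$ subwords of $M_n$ in positions
$(4l,4l+4]$, and let $G_n$ be the number of them which are closed. There
are four closed words of length $4$. Two have one component, and two have
two components. Replacing a closed block by another closed block gives a
closed word again, and does not affect the components outside the block.
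Condition on which blocks are closed, and on all letters outside these
blocks. The closed blocks are then independent and uniform among the four
possibilities. So, conditionally, $\#(M_n)$ is a constant plus a binomial
variable with parameters $(G_n,\frac12)$.

For a uniform word of length $2n$, the number of closed blocks is
binomial with parameters $(\lfloor n/2\rfloor,\frac1{64})$. Such a word
is closed with probability $16^{-n}\Cat_n^2\sim1/(\pi n^3)$. Hence
$\bP(G_n<n/200)$ is exponentially small in $n$. It follows that
$\Var\#(M_n)\ge\bE G_n/4\ge(1-o(1))\,n/800$, and so $\sigma>0$.

Put $P_n(k)=\bP(\#(M_n)=k)$. Consecutive probabilities of the binomial
law with parameters $(m,\frac12)$ differ by at most $C/m$. The
conditional description above therefore gives
\[
|P_n(k+1)-P_n(k)|\le C/n,\qquad\forall\,k\in\bZ.
\]
Fix $\eta>0$ and put $l=\lceil\eta\sqrt n\rceil$. Then
\[
\bigl|P_n(k)-l^{-1}\,\bP(k\le\#(M_n)<k+l)\bigr|\le Cl/n.
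\]
Let $\phi_\sigma$ be the density of $N(0,\sigma^2)$, and put
$t=(k-\kappa n)/\sqrt n$. Distribution functions converge uniformly when
their limit is continuous. So the probability in the last display is
$\int_t^{t+\eta}\phi_\sigma+o(1)$, uniformly in $k$. Since $\phi_\sigma$
is Lipschitz, we obtain
\[
\limsup_{n\to\infty}\ \sup_k\,
\Bigl|\sqrt n\,P_n(k)-\phi_\sigma\Bigl(\frac{k-\kappa n}{\sqrt n}\Bigr)\Bigr|
\le C\eta.
\]
Let $\eta\to0$. Formula (\ref{eqn:llt}) follows from
$\mek_n=\Cat_n^2\,P_n(k)$ and $\Cat_n^2\sim16^n/(\pi n^3)$.
\end{proof}

\begin{remark}
The admissible statistics form a vector space. By the Cram\'er--Wold
theorem, any finite family of them is therefore jointly asymptotically
normal. This applies, for example, to $\#(M_n)$ together with the numbers
of components which pass through exactly $2,4,\ldots,2r$ bridges.
\end{remark}

\heading{Counting meanders with planar separators}

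A random meander has no known description by independent letters, so
Proposition \ref{prop:cut} is not available for it. We use instead the
cuts which exist in every planar graph. The following form of the
separator theorem is \cite[Corollary 3]{LT}: the vertices of a planar
graph on $N$ vertices can be partitioned into sets $V_0,V_1,V_2$ such that
$|V_0|\le16\sqrt N$, $|V_1|\le N/2$, $|V_2|\le N/2$, and no edge joins
$V_1$ to $V_2$. Counting graphs by recursive separation is a known
technique, see e.g.\ \cite{DN}. The point here is that each piece can be
turned into a meander of the same size at small cost.

\begin{definition-and-remark}\label{def:diagram}
$1^o$ A {\em diagram} is a finite set of {\em crossings}, each carrying
four half-edges in a cyclic order, coloured alternately ``river'' and
``road''. Some half-edges are joined in pairs of the same colour to form
edges, and the others are called {\em legs}. Diagrams are considered up to
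isomorphism. By going straight through the crossings, one decomposes a
diagram $\Delta$ into open or closed {\em curves}, each of which is a
river or a road. Let $q(\Delta)$ be the number of curves.

$2^o$ A diagram is {\em spherical} if it has no legs, and each of its
connected components embeds in the oriented sphere with the given cyclic
orders. A {\em fragment} is obtained from a spherical diagram by keeping a
subset of the crossings and the edges between them. The remaining
half-edges at these crossings become legs.

$3^o$ Closing the horizontal line through infinity turns a meander on
$2n$ bridges into a spherical diagram with $2n$ crossings, one river and
one road. We call these {\em meander diagrams}. Every spherical diagram
with one river and one road arises in this way. It arises from at most
$4n$ meanders, since a meander is recovered by choosing a directed river
edge.

$4^o$ A {\em move} cuts an edge into two legs, or joins two legs of the
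same colour, or adds or removes a crossing with four legs. Moves are
reversible. Counting the option of doing nothing, at most $(4v+2)^2$ moves
are available in a diagram with $v$ crossings. So the number of diagrams
within $d$ moves of it is at most
\begin{equation}\label{eqn:ball}
(4v+4d+2)^{2d}.
\end{equation}
\end{definition-and-remark}

\begin{lemma}\label{lemma:repair}
There is an absolute constant $L\in\bN$ such that every fragment $\Delta$
with $2n$ crossings, $n\ge1$, is within $L\,q(\Delta)$ moves of a meander
diagram with $2n$ crossings.
\end{lemma}

\begin{proof}
Put $q=q(\Delta)$. Then $\Delta$ has at most $2q$ legs.

\vspace{6pt}

{\em Step 1: closing the legs.} Let $\Delta_0$ be a connected component of
$\Delta$, drawn on the sphere as part of the spherical diagram from which
$\Delta$ was obtained. The faces of $\Delta_0$ are discs, and each leg
points into one of them. The closed curve of the ambient diagram which
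continues a leg stays in that face until it returns to $\Delta_0$ through
another leg of the same colour. Hence every face contains an even number
of legs of each colour.

In each face, list the river legs in cyclic order. Join the first to the
second, the third to the fourth, and so on, by chords of the disc. Do the
same for the road legs. Chords of the same colour are disjoint. A river
chord meets at most two road chords, each once. Indeed, the road legs on
one side of it are cyclically consecutive, and only the first and the last
of them can have a partner on the other side.

Place a new crossing at each intersection of chords, and do all this for
every component $\Delta_0$. With $O(q)$ moves we obtain a spherical
diagram which has at most $q$ curves, and between $2n$ and $2n+2q$
crossings.

\vspace{6pt}

{\em Step 2: merging the curves.} If the diagram is disconnected, cut one
river edge in each of two components, and rejoin the legs to form the
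connected sum. This merges two rivers.

If the diagram is connected and has at least two roads, then some river
edge has its endpoints on different roads. Take a face adjacent to this
edge. The edges just before and just after it on the boundary of the face
belong to the two roads in question. Cut these two edges, and reconnect
them along the sides of a band inside the face. This merges the two roads.
If there are at least two rivers, proceed in the same way with the colours
exchanged.

Each of these operations takes four moves, keeps the diagram spherical,
and lowers the number of curves by one. After fewer than $q$ operations we
have a meander diagram with $2n'$ crossings, where $n\le n'\le n+q$.

\vspace{6pt}

{\em Step 3: restoring the size.} Every meander has an upper arch which
joins two neighbouring points. If $n'>n$, push such an arch across the
line. This takes a bounded number of moves and leaves a meander on
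$2n'-2$ bridges. Repeating it $n'-n\le q$ times completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:13}]
The upper bound is contained in (\ref{eqn:fekete}). For the lower bound,
fix $n\in\bN$ and put
\[
z=\tfrac12\,(8n+16Ln+2)^{-2L},\qquad
Z(v)=\sum_{\Delta}z^{q(\Delta)},
\]
where the sum runs over all fragments with $v$ crossings.

A fragment with $2n$ crossings has at most $4n$ curves. By Lemma
\ref{lemma:repair} and (\ref{eqn:ball}), the number of such fragments with
exactly $q$ curves is at most $\meone_n\,(8n+16Ln+2)^{2Lq}$. Therefore
\begin{equation}\label{eqn:base}
Z(2n)\le\meone_n\sum_{q\ge1}2^{-q}=\meone_n.
\end{equation}

Next, let $\Delta$ be a fragment with $2v$ crossings. Its underlying graph
is planar, with degrees at most $4$. Apply the separator theorem, and
distribute $V_0$ between $V_1$ and $V_2$ so that both sets have exactly
$v$ elements. At most $d:=\lfloor100\sqrt v\rfloor$ edges join the two
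sets. Cutting them leaves two fragments $\Delta_1,\Delta_2$, with $v$
crossings each. A cut raises the number of curves by at most one, so
$q(\Delta)\ge q(\Delta_1)+q(\Delta_2)-d$. Moreover, $\Delta$ is within $d$
moves of $\Delta_1\sqcup\Delta_2$. By (\ref{eqn:ball}),
\[
Z(2v)\le z^{-d}\,(8v+4d+2)^{2d}\,Z(v)^2.
\]
For $v\ge2n$ we have $\log(1/z)\le C\log v$, and hence
\[
\frac{\log Z(2v)}{2v}\le\frac{\log Z(v)}{v}+C\,\frac{\log v}{\sqrt v}.
\]
Add these inequalities for $v=2n,4n,8n,\ldots$, and use (\ref{eqn:base}).
For every $k$ of the form $2^jn$ we obtain
\[
\frac{\log Z(2k)}{k}\le\frac{\log\meone_n}{n}+C\,\frac{\log(2n)}{\sqrt n}.
\]
On the other hand, meander diagrams are fragments with two curves, so
$Z(2k)\ge z^2\,\meone_k/(4k)$. Letting $j\to\infty$ with $n$ fixed, we
conclude from (\ref{eqn:fekete}) that
\[
0\le\log c^{(1)}-\frac{\log\meone_n}{n}\le C\,\frac{\log(2n)}{\sqrt n}.
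\]
All constants in this argument are effective. Since each $\meone_n$ can be
found by finite enumeration, the last display determines $c^{(1)}$ to any
prescribed accuracy.
\end{proof}

\begin{remark}
Argunov \cite{Ar} recently showed that $\meone_n/\meone_{n-1}$ converges
to $c^{(1)}$. His entropy comparison gives, for $n\ge2$,
\[
\Bigl(\frac{\meone_{n-1}}{\meone_n}-\frac1{c^{(1)}}\Bigr)^2
\le\frac1{2(n-1)}\,\log\frac{(c^{(1)})^n}{\meone_n}.
\]
Theorem \ref{thm:13} bounds the right-hand side, and so supplies a rate:
\[
\meone_n/\meone_{n-1}=c^{(1)}+O\bigl(n^{-1/4}\sqrt{\log n}\bigr).
\]
It remains open whether the factor $e^{-C\sqrt n\log(2n)}$ in Theorem
\ref{thm:13} can be replaced by a power of $n$, as the prediction of
\cite{DGG00} would require.
\end{remark}

\begin{thebibliography}{99}

\bibitem{AP} M.H. Albert, M.S. Paterson.
Bounds for the growth rate of meander numbers,
{\em J. Combin. Theory Ser. A} 112 (2005), 250--262.

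\bibitem{Ar} I. Argunov.
Two-weight enumeration and uniform ratio limits for closed meanders,
arXiv:2611.35290.

\bibitem{Bi} P. Billingsley.
{\em Convergence of probability measures}, second edition, Wiley, 1999.

\bibitem{BGP} J. Borga, E. Gwynne, M. Park.
On the geometry of uniform meandric systems,
{\em Comm. Math. Phys.} 404 (2023), 439--494.

\bibitem{CDDV} S. Caroppo, G. Da Lozzo, G. Di Battista, J. Vihrovs.
Faster planar graph algorithms for connectivity problems via meanders,
arXiv:2610.11944.

\bibitem{CKST} N. Curien, G. Kozma, V. Sidoravicius, L. Tournier.
Uniqueness of the infinite noodle,
{\em Ann. Inst. Henri Poincar\'e D} 6 (2019), 221--238.

\bibitem{DGG97} P. Di Francesco, O. Golinelli, E. Guitter.
Meander, folding, and arch statistics,
{\em Math. Comput. Modelling} 26 (1997), 97--147.

\bibitem{DGG00} P. Di Francesco, O. Golinelli, E. Guitter.
Meanders: exact asymptotics,
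{\em Nuclear Phys. B} 570 (2000), 699--712.

\bibitem{DG} J. Ding, E. Gwynne.
The fractal dimension of Liouville quantum gravity: universality,
monotonicity, and bounds,
{\em Comm. Math. Phys.} 374 (2020), 1877--1934.

\bibitem{DN} Z. Dvo\v{r}\'ak, S. Norine.
Small graph classes and bounded expansion,
{\em J. Combin. Theory Ser. B} 100 (2010), 171--175.

\bibitem{FT} V. F\'eray, P. Th\'evenin.
Components in meandric systems and the infinite noodle,
{\em Int. Math. Res. Not.} (2023); arXiv:2201.11572.

\bibitem{FN} M. Fukuda, I. Nechita.
Enumerating meandric systems with large number of loops,
{\em Ann. Inst. Henri Poincar\'e D} 6 (2019), 607--640.

\bibitem{GNP} I.P. Goulden, A. Nica, D. Puder.
Asymptotics for a class of meandric systems, via the Hasse diagram of
$NC(n)$, {\em Int. Math. Res. Not.} (2020), 983--1034.

\bibitem{HW} J.M. Hammersley, D.J.A. Welsh.
Further results on the rate of convergence to the connective constant of
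the hypercubical lattice, {\em Quart. J. Math.} 13 (1962), 108--110.

\bibitem{JT} S. Janson, P. Th\'evenin.
Central limit theorem for components in meandric systems through high
moments, arXiv:2303.01900.

\bibitem{K} V. Kargin.
Cycles in random meander systems,
{\em J. Stat. Phys.} 181 (2020), 2322--2345.

\bibitem{LZ} S.K. Lando, A.K. Zvonkin.
Meanders, {\em Selecta Math. Soviet.} 11 (1992), 117--144.

\bibitem{LG} J.-F. Le Gall.
Propri\'et\'es d'intersection des marches al\'eatoires I,
{\em Comm. Math. Phys.} 104 (1986), 471--507.

\bibitem{LT} R.J. Lipton, R.E. Tarjan.
A separator theorem for planar graphs,
{\em SIAM J. Appl. Math.} 36 (1979), 177--189.

\bibitem{Lu} M. Lu.
Combinatorics of seaweed meanders, arXiv:2610.25547.

\bibitem{McD} D.R. McDonald.
On local limit theorem for integer-valued random variables,
{\em Theory Probab. Appl.} 24 (1980), 613--619.

\bibitem{N} A. Nica.
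Free probability aspect of irreducible meandric systems, and some related
observations about meanders, arXiv:1506.01345.

\end{thebibliography}

\end{document}
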